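\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{tikz}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Homeo}{Homeo}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Db}{\overline{\mathbb{D}}}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\lc}[2]{{}^{#1}#2}

\title{Non-realizability of all big mapping class groups\\ and of finite index subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every orientable surface of infinite type, no finite index subgroup of the mapping class group, or of the compactly supported mapping class group, can be realized by homeomorphisms. For a surface of genus $g$ with $n$ punctures, the same conclusion holds if and only if $3g-3+n\ge 2$. In particular it holds for every closed surface of genus at least $2$, which answers a question of Farb. We also prove that the pure braid group on at least $4$ strands and the Torelli group in genus at least $4$ cannot be realized by homeomorphisms.
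\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the section problem for mapping class groups of surfaces of finite or infinite type. Surfaces are connected and oriented, and only subsurfaces are allowed to have boundary. For a surface $X$, let
\[
p_X:\Homeo^+(X)\to\Mod(X)
\]
be the map which takes an orientation preserving homeomorphism to its isotopy class. A \emph{realization} of a subgroup $H<\Mod(X)$ is a homomorphism $\rho:H\to\Homeo^+(X)$ with $p_X\circ\rho=\mathrm{id}_H$. The generalized Nielsen realization problem is to decide which subgroups have one.

For closed surfaces, finite subgroups are realizable by Kerckhoff's theorem \cite{Ker}. Morita \cite{Mor} proved that in large genus no finite index subgroup is realized by $C^2$ diffeomorphisms. For homeomorphisms, Markovic \cite{Mar} and Markovic--\v{S}ari\'c \cite{MS} proved that the whole group $\Mod(S_g)$ has no realization when $g\ge2$. Chen--Salter \cite{CS} found an elementary proof, and Chen \cite{Chen} treated the braid groups $B_n$ for $n\ge 6$. These arguments for homeomorphisms rely on torsion, either in the group itself or in a subquotient, and they do not apply to general subgroups of finite index. Farb \cite[Question 6.6]{Farb} asked whether some finite index subgroup of $\Mod(S_g)$ is realizable; see also Mann--Tshishiku \cite[Problem 2.14]{MT}. The closest results we know assume that the realization preserves area. Under that assumption, Chen--Markovic \cite{CM} excluded the Torelli group for $g\ge6$, and Chen \cite{ChenPure} excluded the pure braid group for $n\ge9$.

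For surfaces of infinite type, finite subgroups are again realizable, by Afton--Calegari--Chen--Lyman \cite{ACCL}. Chen--He \cite{CH} proved two negative results. First, if $X$ has genus at least $3$, the compactly supported mapping class group has no realization by compactly supported homeomorphisms. Second, $\Mod(X)$ has no realization for certain planar surfaces with a symmetry of order $6$, such as the complement of a Cantor set. We remove the hypotheses on genus, support and symmetry, and we allow passage to any subgroup of finite index.

\subsection{Statement of results}
Put $\xi(X)=3g-3+n$ if $X$ has genus $g$ and $n$ punctures, and $\xi(X)=\infty$ if $X$ has infinite type. Let $\Mod_c(X)<\Mod(X)$ be the image of the group $\Homeo^+_c(X)$ of compactly supported homeomorphisms.

\begin{thm}\label{compact}
If $\xi(X)\ge2$, then no finite index subgroup of $\Mod_c(X)$ has a realization in $\Homeo^+(X)$. In particular, $\Homeo_c^+(X)\to\Mod_c(X)$ has no section over any subgroup of finite index.
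\end{thm}

The obstruction lives on a small subsurface. For a compact subsurface $\Sigma\subset X$, let $\Mod(\Sigma)$ be its mapping class group relative to the boundary. Let $Z<\Mod(\Sigma)$ be the central subgroup generated by the boundary twists, and let $\iota:\Mod(\Sigma)\to\Mod_c(X)$ be extension by the identity.

\begin{thm}\label{local}
Let $\Sigma\subset X$ be a compact $\pi_1$-injective subsurface which is a five-holed sphere or a two-holed torus. Let $\Gamma<\Mod(\Sigma)$ be a subgroup such that every element of $\Mod(\Sigma)$ has a positive power in $\Gamma Z$. Then there is no homomorphism $\rho:\Gamma\to\Homeo^+(X)$ with $p_X\circ\rho=\iota|_\Gamma$.
\end{thm}

To prove this, we pass to the cover of $X$ corresponding to $\Sigma$. This cover has finite type, which removes the difficulty with non-compact supports pointed out in \cite{CH}. A realization then determines open ``half-planes'' in the compactified universal cover, associated to lifts of simple closed curves, and disjoint curves give nested half-planes. Three lines which cross each other cut the circle at infinity into six sectors. We ask which sectors can be joined by a path that stays in at least two of three given half-planes. The answer is monotone in the half-planes, and it is invariant under the realization. It is therefore unchanged by any monotone move which can be iterated until it becomes an element of the group. A combination of such moves rotates the six sectors by one step, and this is incompatible with the topology of the disc.

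The idea that a commuting Anosov map confines the orbits of a realized Dehn twist is due to Markovic \cite{Mar}, and it was extended to pseudo-Anosov maps in \cite{CM}. Lemma \ref{interval} is a version of this idea, proved by a shadowing estimate in the manner of Handel \cite{Han}. We do not use minimal decompositions or torsion in the realized group.

Since Theorem \ref{local} places no condition on supports, it also settles the problem for the whole mapping class group.

\begin{thm}\label{whole}
Some finite index subgroup of $\Mod(X)$ has a realization if and only if $\xi(X)\le1$. In particular, if $X$ has infinite type or is closed of genus at least $2$, then $p_X$ has no section over any subgroup of finite index.
\end{thm}

It applies to several other classical groups as well.

\begin{cor}\label{others}
No finite index subgroup of any of the following groups is realized by homeomorphisms:
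\begin{enumerate}
\item the braid group $B_n$, acting on the disc with $n\ge4$ marked points;
\item the Torelli group of a closed surface of genus $g\ge4$;
\item the Johnson kernel of a closed surface of genus $g\ge5$;
\item the handlebody group of genus $g\ge3$, acting on the boundary surface.
\end{enumerate}
\end{cor}

The bound in (1) is sharp. We do not claim this for the other three bounds. In particular, the Torelli group of genus $3$ is not covered by our argument.

\subsection{Organization of the paper}
Section \ref{sec_geom} translates the results into the language of flat bundles. In Section \ref{sec_half} we construct the half-planes, and in Section \ref{sec_chords} we describe the combinatorics of their nesting. Theorem \ref{local} is proved in Section \ref{sec_proof}. The remaining statements are deduced in Section \ref{sec_cons}.

\section{Geometric interpretation}\label{sec_geom}
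An oriented $X$-bundle over a base $B$ is \emph{topologically flat} if it is isomorphic to $(\widetilde B\times X)/\pi_1(B)$ for some action of $\pi_1(B)$ on $X$ by homeomorphisms. Such an action lifts the monodromy $\pi_1(B)\to\Mod(X)$. Theorem \ref{whole} therefore shows that when $\xi(X)\ge2$, the universal $X$-bundle is not topologically flat, and does not become so on any finite cover of its base. For example, let $g\ge 2$ and let $H<\Mod(S_g)$ be torsion-free of finite index. Then the universal curve over the corresponding cover of moduli space carries no topological flat structure. By Corollary \ref{others}, the same is true over Torelli space when $g\ge4$.

\section{The half-planes of a realization}\label{sec_half}
From here to the end of Section \ref{sec_proof}, we assume that a homomorphism $\rho$ as in Theorem \ref{local} exists. For standard facts on mapping class groups and geodesic laminations we refer to \cite{FM,CB}.

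\subsection{Reduction to finite type}
Let $S\to X$ be the cover corresponding to $\pi_1(\Sigma)$. The subsurface $\Sigma$ lifts homeomorphically to a compact core of $S$, whose complement consists of one annulus for each boundary component. Thus $S$ is a five-punctured sphere or a twice-punctured torus. The core is the only component of the preimage of $\Sigma$ with non-abelian fundamental group. Hence a deck transformation must preserve the core, and so must be trivial.

Each element of $\rho(\Gamma)$ is isotopic to a homeomorphism supported in $\Sigma$, so it lifts to $S$. The lift is unique, and we obtain a homomorphism $\Gamma\to\Homeo^+(S)$. It covers the natural map $\Mod(\Sigma)\to\PMod(S)$, which is surjective with kernel $Z$. Let $G<\Homeo^+(S)$ be its image.

Give $S$ a complete hyperbolic metric of finite area. In the torus case, choose the metric to be invariant under an involution which has four fixed points and exchanges the punctures. For a simple closed geodesic $\gamma$, exactly one component $Y_\gamma$ of $S\setminus\gamma$ is a four-holed sphere or a one-holed torus. If there is another component, it is a twice-punctured disc. Let $A_\gamma<G$ consist of the elements whose mapping class is a power, possibly trivial, of the Dehn twist $T_\gamma$. We will use only the following two properties of $G$.
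\begin{enumerate}
\item[(G1)] Every element of $\PMod(S)$ has a positive power represented by an element of $G$.
\item[(G2)] For each $\gamma$ there is $f\in G$ which commutes with $A_\gamma$, and whose mapping class is supported on $Y_\gamma$ and is pseudo-Anosov there.
\end{enumerate}
The first is the hypothesis on $\Gamma$. For the second, take $\varphi\in\Mod(\Sigma)$ which is supported and pseudo-Anosov on the subsurface corresponding to $Y_\gamma$. Some $\varphi^Nz$ with $N\ge1$ and $z\in Z$ lies in $\Gamma$, and it commutes with $\langle T_\gamma\rangle Z$.

\subsection{Sides and their half-planes}
Let $\D$ be the universal cover of $S$, and let $\Db=\D\cup\partial\D$ be its compactification. Every lift of a homeomorphism of $S$ extends to a homeomorphism of $\Db$, and the boundary values do not change when an isotopy is lifted \cite{CC}. Let $\Gt<\Homeo^+(\Db)$ be the group of all lifts of elements of $G$.

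\begin{defn}
A \emph{side} is a pair $s=(l,\Omega)$, where $l\subset\D$ is a lift of a simple closed geodesic $\gamma$, and $\Omega$ is a component of the preimage of $Y_\gamma$ adjacent to $l$. We attach the following objects to $s$.
\begin{itemize}
\item $I(s)\subset\partial\D$ is the open arc cut off by $l$ on the side of $\Omega$.
\item $A(s)<\Gt$ is the group of lifts of elements of $A_\gamma$ which fix the limit set of $\Omega$ pointwise.
\item $B(s)$ is the set of $p\in\Db$ such that the closure of the orbit $A(s)p$ contains neither endpoint of $l$.
\item $U(s)$ is the interior of $B(s)$ in $\Db$. We call it the \emph{half-plane} of $s$.
\end{itemize}
\end{defn}

We make no claim that $U(s)$ is connected. A side is determined by its arc, and $\Gt$ permutes the sides through its action on $\partial\D$. The definitions are natural, so
\begin{equation}\label{equiv}
gI(s)=I(gs),\qquad gU(s)=U(gs)\qquad\text{for all } g\in\Gt.
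\end{equation}

\begin{lemma}\label{interval}
For every side $s$ we have $I(s)\subset U(s)$.
\end{lemma}
\begin{proof}
Take $f$ as in (G2), and let $h\in\Gt$ be a lift of $f$ which preserves $s$. For $T\in A(s)$, the commutator $[h,T]$ is a deck transformation fixing the limit set of $\Omega$ pointwise. So $h$ commutes with $A(s)$.

Fix $x\in I(s)$ and a geodesic ray from a point of $l$ to $x$. The stable and unstable geodesic laminations of $f$ are compact subsets of $Y_\gamma$, and together they fill $Y_\gamma$. The complementary region of their union which is adjacent to $l$ in $\Omega$ therefore lies within bounded distance of $l$. Hence the ray crosses a lifted leaf of one of the two laminations. Let $\Lambda$ be the set of lifts to $\Omega$ of the leaves of that lamination. Let $m$ be the transverse measure on $\Lambda$, which has full support and no atoms. For $g\in\Gt$ and a geodesic $L$, write $g_*L$ for the geodesic with the same endpoints as $g(L)$. Replacing $h$ by $h^{-1}$ if necessary, we may assume that $m(h_*E)=\lambda\, m(E)$ for $E\subset\Lambda$, where $\lambda>1$. For $p,q\in\D$, put
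\[
d(p,q)=m\{L\in\Lambda : L\text{ separates }p\text{ from }q\}.
\]

Let $g$ be either $h$ or an element of $A(s)$. Call $L\in\Lambda$ \emph{bad} for $p\in\D$ if $p$ and $gp$ do not lie on corresponding sides of $L$ and $g_*L$. We claim that the set of bad leaves has measure bounded independently of $p$. Indeed, $g$ covers a homeomorphism homotopic to a bi-Lipschitz map of $S$, and the tracks of the homotopy are bounded over the compact lamination. By the Morse lemma, there is $R$ such that $g(L)$ lies within distance $R$ of $g_*L$ for every $L\in\Lambda$. If $L$ is bad for $p$, then $g_*L$ passes within distance $R$ of $gp$. The measure of the set of leaves meeting a ball of radius $R$ is uniformly bounded, again by compactness. This proves the claim.

For $g=h$, the claim gives a constant $C$ such that
\[
d(hp,hq)\ge\lambda\, d(p,q)-C\qquad\text{for all }p,q\in\D.
\]
For $g=T\in A(s)$ we have $T_*L=L$ for all $L\in\Lambda$, so the claim shows that $\delta=\sup_p d(p,Tp)$ is finite. Since $Th=hT$,
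\[
\delta\ge d(hp,hTp)\ge\lambda\, d(p,Tp)-C\qquad\text{for all }p\in\D.
\]
Thus $\delta\le C_0:=C/(\lambda-1)$, and this bound is independent of $T$.

Choose leaves $L_1,L_2\in\Lambda$ which the ray crosses in this order, such that the leaves separating them have positive measure. For large $n$, the leaves separating $h_*^nL_1$ from $h_*^nL_2$ have measure greater than $C_0$. Let $V_i$ be the component of $\Db\setminus\overline{h^n_*L_i}$ which does not contain $l$. By the bound above, every $T\in A(s)$ maps $V_2\cap\D$ into $V_1$, and hence maps $V_2$ into $\overline{V_1}$. No leaf is asymptotic to $l$, so $\overline{V_1}$ contains neither endpoint of $l$. Therefore $V_2\subset U(s)$. Finally, $h^nx\in V_2$, and $U(s)$ is $h$-invariant by \eqref{equiv}. Hence $x\in U(s)$.
\end{proof}

Two distinct sides $(l,\Omega)$ and $(l',\Omega')$ over the same geodesic $\gamma$ are \emph{opposite} in either of the following cases:
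\begin{itemize}
\item $\gamma$ is nonseparating and $l=l'$;
\item $\gamma$ is separating, and $l,l'$ bound the same component of the preimage of the twice-punctured disc.
\end{itemize}

\begin{lemma}\label{opposite}
If $s$ and $s'$ are opposite, then $B(s)\cap B(s')=\emptyset$.
\end{lemma}
\begin{proof}
By (G1), some element of $G$ represents $T_\gamma^n$ with $n\ge1$. It has lifts $T\in A(s)$ and $T'\in A(s')$. Let $\tau$ generate the stabilizer of $l$ in $\pi_1(S)$; it commutes with $T$. If $p\in B(s)$, the points $T^jp$ stay in a compact set which misses the fixed points of $\tau$. So for either sign, $(\tau^{\pm n}T)^jp=\tau^{\pm nj}T^jp$ converges to an endpoint of $l$ as $j\to\infty$.

If $\gamma$ is nonseparating, then $T'=\tau^{\pm n}T$, and so $p\notin B(s')$. If $\gamma$ is separating, let $T_0$ be the lift which fixes the limit set of the region between $l$ and $l'$. Then $T_0=\tau^{\pm n}T$, so $T_0^jp$ converges to an endpoint of $l$. In the same way, $T_0^jp$ converges to an endpoint of $l'$ when $p\in B(s')$. The lines $l$ and $l'$ have no common endpoint, and the lemma follows.
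\end{proof}

\begin{lemma}\label{facing}
Let $s=(l,\Omega)$ and $s'=(l',\Omega')$ be sides with $l\subset\Omega'$ and $l'\subset\Omega$. Then
\[
I(s)\cup I(s')=\partial\D\qquad\text{and}\qquad U(s)\cup B(s')=\Db.
\]
\end{lemma}
\begin{proof}
Each of the two arcs contains the endpoints of the other, which gives the first equality. The group $A(s')$ fixes the endpoints of $l$, so it preserves $s$ and $U(s)$. Thus $\Db\setminus U(s)$ is a compact $A(s')$-invariant set. By Lemma \ref{interval}, it misses the endpoints of $l'$. It is therefore contained in $B(s')$.
\end{proof}

\section{Chords and hexagons}\label{sec_chords}

\subsection{Stars and chords}
We treat the two possibilities for $S$ together. Let $P\subset\mathbb S^2$ be a set of five points, and fix a base point $*\notin P$. In the sphere case, identify $S$ with $\mathbb S^2\setminus P$. In the torus case, identify the quotient of $S$ by the involution with the orbifold in which four points of $P$ are cone points of order $2$ and the fifth is a puncture. In both cases, after choosing a lift $\tilde *\in\D$, the group $\pi_1(\mathbb S^2\setminus P,*)$ acts on $\D$ through a Fuchsian group which contains $\pi_1(S)$ with index at most $2$. We write
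\[
x^z=z^{-1}xz,\qquad \lc{z}{x}=zxz^{-1}.
\]

Take five arcs from $*$ to the five points of $P$, disjoint except at $*$ and numbered clockwise around $*$. Let $g_i\in\pi_1(\mathbb S^2\setminus P,*)$ be the loop which follows the $i$th arc, goes clockwise around its endpoint, and returns. We call $(g_1,\dots,g_5)$ a \emph{star}; it satisfies $g_1\cdots g_5=1$. The orientation preserving homeomorphisms of $(\mathbb S^2,P,*)$ act transitively on stars. The set of stars is closed under cyclic permutations and under the classical Hurwitz moves on adjacent entries,
\[
(x,z)\mapsto(z,x^z),\qquad (x,z)\mapsto(\lc{x}{z},x).
\]

\begin{defn}
A \emph{chord} is an ordered pair $k=(a,b)$ of distinct entries of a star. Its \emph{reverse} is $\bar k=(b,a)$. We write
\[
(a,b)\succ(a',b')
\]
if $a,a',b',b$ are four distinct entries of one star and occur in this cyclic order. We write $k\gg k'$ if there is a chain $k\succ\dots\succ k'$ with at least two steps. The symbols $\prec$ and $\ll$ denote the converse relations.
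\end{defn}

Note that $k\prec k'$ if and only if $\bar k\succ\bar k'$.

A chord $k=(a,b)$ determines a side $s(k)$ as follows. By Hurwitz moves, we can complete $k$ to a star $(a,t_1,t_2,t_3,b)$. The element $ba=(t_1t_2t_3)^{-1}$ represents a simple closed curve with the two points of the chord on its right and the other three points on its left. Its axis $l$ covers a simple closed geodesic $\gamma$ of $S$. This geodesic is nonseparating exactly when both points of the chord are cone points. The region $\Omega$ to the left of $l$ covers $Y_\gamma$, and its stabilizer in the Fuchsian group is generated by $t_1,t_2,t_3$. Put $s(k)=(l,\Omega)$, and abbreviate $I(s(k))$, $B(s(k))$, $U(s(k))$ to $I(k)$, $B(k)$, $U(k)$. Thus $I(k)$ runs clockwise from the repelling fixed point of $ba$ to its attracting fixed point.

The next proposition contains everything we will need about the realization.

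\begin{prop}\label{axioms}
The sets $I(k)$ and $U(k)$ have the following properties.
\begin{enumerate}
\item $I(k)\subset U(k)$ and $U(k)\cap U(\bar k)=\emptyset$.
\item If $k\prec k'$, then $I(\bar k)\cup I(k')=\partial\D$, $\ I(k)\subset I(k')$ and $U(k)\subset U(k')$.
\item If $k\ll k'$, then $U(\bar k)\cup U(k')=\Db$.
\item For every orientation preserving homeomorphism $\varphi$ of $(\mathbb S^2,P,*)$, there are $N\ge1$ and $g\in\Gt$ such that $gI(k)=I(\varphi^Nk)$ and $gU(k)=U(\varphi^Nk)$ for all chords $k$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $k=(a,b)$. If $a$ and $b$ both act as involutions, then $ab$ and $ba$ have the same axis with opposite orientations. Otherwise, their axes are distinct boundary lines of the region stabilized by $\langle a,b\rangle$. So $s(k)$ and $s(\bar k)$ are opposite, and Lemmas \ref{interval} and \ref{opposite} apply.

(2) Write $k'=(a,b)$ and $k=(a',b')$. In a star $(a,t_1,t_2,t_3,b)$ we may take $t_1=a'$ and $t_2=b'$. Then $a'b'$ is a non-peripheral element of $\langle t_1,t_2,t_3\rangle$. So the line of $s(\bar k)$ lies in the region of $s(k')$. Since $\bar k\succ\bar k'$, the same holds with the two sides exchanged. Lemma \ref{facing} gives $I(\bar k)\cup I(k')=\partial\D$ and
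\begin{equation}\label{cover}
\Db\setminus U(\bar k)\subset B(k').
\end{equation}
By (1), it follows that $I(k)\subset I(k')$ and $U(k)\subset B(k')$. As $U(k)$ is open, it lies in $U(k')$.

(3) By (2) it is enough to consider a chain $k\prec k''\prec k'$. Applying \eqref{cover} to $k\prec k''$ and to $\bar k'\prec\bar k''$ shows that a point outside $U(\bar k)\cup U(k')$ lies in $B(k'')\cap B(\bar k'')$. This set is empty by Lemma \ref{opposite}.

(4) After passing to a power, $\varphi$ fixes $P$ pointwise. It then has a lift $\tilde\varphi$ to $\D$ fixing $\tilde *$, which covers a homeomorphism of $S$ and satisfies $\tilde\varphi I(k)=I(\varphi k)$. By (G1), some positive power of $\tilde\varphi$ has the same boundary values as an element $g\in\Gt$. Now use \eqref{equiv}.
\end{proof}

\subsection{Hexagons}
To a star $F=(u,a,b,c,v)$ we associate the six elements
\[
(h_0,h_1,\dots,h_5)=(u,\ a,\ c,\ v,\ c^v,\ \lc{u}{a})
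\]
and the six chords $k_j(F)=(h_j,h_{j+3})$, with indices in $\mathbb Z/6$. Thus $k_{j+3}(F)$ is the reverse of $k_j(F)$, and
\[
k_3(F)=(v,u),\qquad k_1(F)=(a,c^v),\qquad k_5(F)=(\lc{u}{a},c).
\]
Put
\[
I_j(F)=I(k_j(F)),\qquad \sigma_j(F)=I_j(F)\cap I_{j-2}(F).
\]
We call $\sigma_j(F)$ the $j$th \emph{sector}; see Figure \ref{fig}. We say that $F$ is \emph{special} if the loop $b$ goes around a puncture rather than a cone point. In the sphere case every star is special.

\begin{figure}[h]
\begin{tikzpicture}[scale=1.4]
\draw (0,0) circle (1);
\draw (180:1)--(0:1);
\draw (120:1)--(300:1);
\draw (60:1)--(240:1);
\node[left] at (180:1) {$u$};
\node[above left] at (120:1) {$a$};
\node[above right] at (60:1) {$c$};
\node[right] at (0:1) {$v$};
\node[below right] at (300:1) {$c^v$};
\node[below left] at (240:1) {$\lc{u}{a}$};
\foreach \j/\t in {0/150,1/90,2/30,3/330,4/270,5/210}{\node at (\t:0.75) {$\sigma_{\j}$};}
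\end{tikzpicture}
\caption{A schematic picture of the chords and sectors of a special star.}
\label{fig}
\end{figure}

\begin{lemma}\label{hexagon}
If $F$ is special, there are disjoint arcs $J_0,\dots,J_5\subset\partial\D$, in clockwise order, such that $I_j(F)$ begins in $J_j$ and ends in $J_{j+3}$. Consequently the sectors are disjoint nonempty open arcs in clockwise order. Moreover, the initial point of $\sigma_j$ is not in $I_j\cup I_{j+2}$, and its terminal point is not in $I_{j-2}\cup I_{j+2}$.
\end{lemma}
\begin{proof}
Put $y=c^v$, so that $(u,a,b,v,y)$ is a star. Join the puncture of $b$ to the other four points of $P$ by disjoint arcs whose interiors miss the arcs of $u,a,v,y$. The complement lifts to a fundamental polygon containing $\tilde *$, with side pairings $u,a,v,y$. Four of its ideal vertices lie over the puncture of $b$. They divide $\partial\D$ into open arcs $E_u,E_a,E_v,E_y$, in clockwise order.

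Each $t\in\{u,a,v,y\}$ maps the complement of $\overline{E_t}$ onto an initial segment of $E_t$, and $t^{-1}$ maps it onto a terminal segment. These segments are disjoint unless $t$ acts as an involution, in which case both are equal to $E_t$. In particular, $uE_a$ precedes both $u^{\pm1}E_v$ inside $E_u$, and $vE_y$ precedes both $v^{\pm1}E_u$ inside $E_v$.

The terminal point of $I_{j+3}$ and the initial point of $I_j$ are the attracting fixed points of $h_j^{\epsilon}h_{j+3}^{\epsilon}$ for $\epsilon=1$ and $\epsilon=-1$. As words in $u,a,v,y$, these elements are cyclically reduced, so ping-pong locates their attracting fixed points:
\[
\begin{array}{c|cccccc}
j&0&1&2&3&4&5\\ \hline
\text{word}&u^\epsilon v^\epsilon&a^\epsilon y^\epsilon&vy^\epsilon v^{-1}ua^\epsilon u^{-1}&v^\epsilon u^\epsilon&y^\epsilon a^\epsilon&ua^\epsilon u^{-1}vy^\epsilon v^{-1}\\
\text{location}&u^\epsilon E_v&E_a&vE_y&v^\epsilon E_u&E_y&uE_a
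\end{array}
\]
This gives the arcs $J_j$. The sector $\sigma_j$ runs from the initial point of $I_j$, which is in $J_j$, to the terminal point of $I_{j-2}$, which is in $J_{j+1}$. Consecutive sectors are disjoint because $I_{j-2}\cap I_{j+1}=\emptyset$. The last assertion holds because $I_{j+2}$ runs from $J_{j+2}$ to $J_{j+5}$.
\end{proof}

\subsection{Monotone moves}
We now find enough instances of the relation $\gg$. This subsection is purely algebraic.

\begin{lemma}\label{zigzag}
For every star $(g_1,\dots,g_5)$ we have
\[
\textup{(Z1)}\quad (g_1,g_4)\gg(g_2,\ g_1^{g_2g_3}),\qquad\qquad
\textup{(Z2)}\quad (g_1,g_4)\gg(\lc{g_2g_3}{g_4},\ g_3).
\]
\end{lemma}
\begin{proof}
For (Z1), put $p=\lc{g_2}{g_3}$ and $q=\lc{g_4}{g_5}$. Hurwitz moves give the stars
\[
(g_1,p,g_2,q,g_4)\qquad\text{and}\qquad(p,g_2,g_1^{g_2g_3},q,g_4).
\]
They show that $(g_1,g_4)\succ(p,q)\succ(g_2,g_1^{g_2g_3})$. For (Z2), put $p=g_5^{g_1}$ and $q=g_2^{g_3}$, and use the stars
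\[
(g_1,p,g_3,q,g_4)\qquad\text{and}\qquad(g_1,p,\lc{g_2g_3}{g_4},g_3,q)
\]
in the same way.
\end{proof}

Define two bijections of the set of stars, written on the right. For $F=(u,a,b,c,v)$, let
\[
F\alpha=(u,b,a^b,c,v),\qquad F\beta=(u,a,\lc{b}{c},b,v).
\]
Let $W$ be the semigroup of words generated by $\alpha\beta$, $\beta\alpha$, $\alpha\alpha\beta$ and $\beta\beta\alpha$. With $y=c^v$, define two auxiliary chords
\[
n(F)=(a,\lc{y}{u}),\qquad n'(F)=(u^a,y).
\]

\begin{lemma}\label{monotone}
For every star $F$ and every $w\in W$,
\[
k_1(F)\gg k_1(Fw),\qquad k_3(F)=k_3(Fw),\qquad k_5(F)\gg k_5(Fw).
\]
In addition, $n(F)\gg k_1(F\beta\beta\alpha)$.
\end{lemma}
\begin{proof}
The statement about $k_3$ is clear. From the definitions,
\[
k_1(F)=(a,y),\quad k_1(F\alpha\beta)=(b,a^{bv}),\quad k_1(F\beta\alpha)=(\lc{b}{c},b^v),
\]
\[
n(F\alpha)=(b,\lc{y}{u}),\qquad n'(F\beta)=(u^a,b^v).
\]
Each row of the following table results from applying the stated rule to the stated star.
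\[
\begin{array}{clll}
&\text{relation}&\text{rule}&\text{star}\\ \hline
\text{(i)}&k_1(F)\gg k_1(F\alpha\beta)&\text{(Z1)}&(a,b,v,y,u)\\
\text{(ii)}&k_1(F)\gg k_1(F\beta\alpha)&\text{(Z2)}&(a,v,b^v,y,u)\\
\text{(iii)}&k_1(F)\succ n(F\alpha)&\text{definition}&(a,b,v,\lc{y}{u},y)\\
\text{(iv)}&n(F)\gg k_1(F\alpha\beta)&\text{(Z1)}&(a,b,v,\lc{y}{u},y)\\
\text{(v)}&k_1(F)\succ n'(F\beta)&\text{definition}&(a,u^a,v,b^v,y)\\
\text{(vi)}&n'(F)\gg k_1(F\beta\alpha)&\text{(Z2)}&(u^a,v,b^v,y,a)\\
\text{(vii)}&n(F)\gg n'(F\beta)&\text{(Z2)}&(a,v,b^v,\lc{y}{u},y)
\end{array}
\]
In (ii) and (vi) we use $\lc{bv}{y}=\lc{b}{c}$. In (vii) we use $bvy=bcv=(ua)^{-1}$, which gives $\lc{bvy}{u}=u^a$.

These relations hold for every star. So (iii) followed by (iv) gives $k_1(F)\gg k_1(F\alpha\alpha\beta)$, and (v) followed by (vi) gives $k_1(F)\gg k_1(F\beta\beta\alpha)$. Together with (i) and (ii), this proves the statement about $k_1$. Similarly, (vii) followed by (vi) gives the statement about $n(F)$.

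The argument for $k_1$ used only cyclic permutations, Hurwitz moves and the definition of $\succ$. These rules are unchanged if every tuple and every product is read backwards, which exchanges $x^z$ with $\lc{z}{x}$. Under this symmetry $u$ is exchanged with $v$, $a$ with $c$, $\alpha$ with $\beta$, and $k_1=(a,c^v)$ with $k_5=(\lc{u}{a},c)$. The generating set of $W$ is preserved, so the statement about $k_5$ follows.
\end{proof}

The moves $\alpha$ and $\beta$ keep the chord $(u,v)$ fixed. To change this chord, define
\[
rF=(a,\ v,\ b^v,\ \lc{y}{u},\ y),\qquad\text{where } y=c^v.
\]
This is a star. It comes from turning the cross $(u,a,v,y)$ by a quarter turn. Applying $r$ twice gives $r^2F=(v,y,b^{vy},\lc{u}{a},u)$, and hence
\begin{equation}\label{half}
k_j(r^2F)=k_{j+3}(F)\qquad\text{for all }j.
\end{equation}

\begin{lemma}\label{turn}
For every star $F$ there are stars $F^+$ and $F^-$, obtained from $F$ and $rF$ respectively by the moves $\alpha^{\pm1}$ and $\beta^{\pm1}$, such that
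\[
k_{j-1}(F^-)\ll k_j(F^+)\qquad\text{for } j=0,2,4.
\]
If $F$ is special, then $F^+$ and $F^-$ can be taken to be special.
\end{lemma}
\begin{proof}
Let $F^+=F(\beta\beta\alpha)^6$. This star lies in $FW$ and also in $(F\beta)W$. Reversing the chords in Lemma \ref{monotone}, we obtain
\[
k_0(F^+)=(u,v),\qquad k_2(F^+)\gg k_2(F\beta)=(b,\lc{u}{a}),\qquad k_4(F^+)\gg k_4(F)=(y,a).
\]

Next, consider the stars
\[
K=(a,b,v,\lc{y}{u},y),\qquad H=(a,u^a,b,v,y).
\]
We have $K\alpha=rF$. We also have $K\beta=H\alpha$, since both equal $(a,b,u^{ab},v,y)$. Let $F^-=H(\alpha\beta\cdot\alpha\alpha\beta)^6$. Since
\[
H\,\alpha\beta\cdot\alpha\alpha\beta=K\,\beta\beta\alpha\cdot\alpha\beta,
\]
this star lies in $HW$ and also in $(K\beta\beta\alpha)W$. Lemma \ref{monotone} gives
\[
k_5(F^-)\ll k_5(H)=(u,v),\qquad k_1(F^-)\ll k_1(K\beta\beta\alpha)\ll n(K)=(b,\lc{u}{a}),\qquad k_3(F^-)=(y,a).
\]
Comparing the two lists proves the three inequalities.

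If $F$ is special, then so is $H$. The sixth power of any word in $\alpha,\beta$ returns each marked point to its original position in the star. So $F^+$ and $F^-$ are special too.
\end{proof}

\section{The proof of Theorem \ref{local}}\label{sec_proof}
For a star $F$ and $j\in\mathbb Z/6$, let $M_j(F)$ be the open set of points of $\Db$ which lie in at least two of
\[
U(k_j(F)),\qquad U(k_{j+2}(F)),\qquad U(k_{j+4}(F)).
\]
This set depends only on $F$ and the parity of $j$. It contains the sectors $\sigma_j(F)$, $\sigma_{j+2}(F)$ and $\sigma_{j+4}(F)$. Consider the statement
\[
Q_j(F):\qquad\text{there is a path in $M_j(F)$ from $\sigma_j(F)$ to $\sigma_{j+2}(F)$.}
\]
Since $\sigma_j=I_j\cap I_{j+4}$ and $\sigma_{j+2}=I_j\cap I_{j+2}$, the statement $Q_j(F)$ depends only on the ordered triple $(k_j(F),k_{j+2}(F),k_{j+4}(F))$. By Proposition \ref{axioms}(2), it is \emph{monotone}: it remains true if any of the three chords is replaced by one which is larger for $\ll$.

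\begin{lemma}\label{recur}
For every star $F$ and every $j$, the statements $Q_j(F)$, $Q_j(F\alpha)$ and $Q_j(F\beta)$ are equivalent.
\end{lemma}
\begin{proof}
Let $w\in W$. Choose an orientation preserving homeomorphism $\varphi$ of $(\mathbb S^2,P,*)$ with $\varphi F=Fw$. Hurwitz moves commute with $\varphi$, so $\varphi^NF=Fw^N$ for all $N\ge1$. By Proposition \ref{axioms}(4), there is $N\ge1$ such that an element of $\Gt$ carries the arcs and half-planes of $F$ to those of $Fw^N$. Hence $Q_j(Fw^N)$ is equivalent to $Q_j(F)$.

For even $j$, Lemma \ref{monotone} and monotonicity give
\[
Q_j(F)\Rightarrow Q_j(Fw)\Rightarrow\dots\Rightarrow Q_j(Fw^N).
\]
For odd $j$, they give the opposite implications. In both cases $Q_j(F)\Leftrightarrow Q_j(Fw)$. As this holds for every star,
\[
Q_j(F\alpha)\Leftrightarrow Q_j(F\alpha\cdot\alpha\beta)\Leftrightarrow Q_j(F),\qquad
Q_j(F\beta)\Leftrightarrow Q_j(F\beta\cdot\beta\alpha)\Leftrightarrow Q_j(F).\qedhere
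\]
\end{proof}

\begin{lemma}\label{none}
If $F$ is special, then $Q_j(F)$ is false for every $j$.
\end{lemma}
\begin{proof}
Let $F$ be any star. By Lemma \ref{turn} and monotonicity, $Q_{j-1}(F^-)$ implies $Q_j(F^+)$ for even $j$. By Lemma \ref{recur}, this means that
\begin{equation}\label{step}
Q_{j-1}(rF)\Rightarrow Q_j(F)
\end{equation}
for even $j$. Applying this to $r^2F$ and using \eqref{half}, we see that \eqref{step} holds for odd $j$ as well. Therefore, for all $j$,
\[
Q_{j+1}(F)\Leftrightarrow Q_{j-2}(r^2F)\Rightarrow Q_{j-1}(rF)\Rightarrow Q_j(F).
\]

Now suppose that $F$ is special and that $Q_{j+1}(F)$ holds. Then there is a path in $M_{j+1}(F)$ from $\sigma_{j+1}$ to $\sigma_{j+3}$, and a path in $M_j(F)$ from $\sigma_j$ to $\sigma_{j+2}$. By Lemma \ref{hexagon} their endpoints are linked on $\partial\D$, so the two paths meet. A common point lies in two of the three half-planes defining $M_j(F)$ and in two of their three opposites. It thus lies in $U(k)\cap U(\bar k)$ for some chord $k$, contrary to Proposition \ref{axioms}(1).
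\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Choose a special star $F$, and let $F^+$ and $F^-$ be the special stars given by Lemma \ref{turn}. The reverse of $k_{j-1}(F^-)$ is $k_{j+2}(F^-)$. So Proposition \ref{axioms}(2) and (3) give
\[
I_j(F^+)\cup I_{j+2}(F^-)=\partial\D,\qquad U(k_j(F^+))\cup U(k_{j+2}(F^-))=\Db\qquad (j=0,2,4).
\]
It follows from the second equality that the open sets $M^+=M_0(F^+)$ and $M^-=M_0(F^-)$ cover $\Db$.

Let $j$ be even. By Lemma \ref{hexagon} and the first equality, the initial point of $\sigma_j(F^+)$ lies in
\[
I_{j+2}(F^-)\cap I_{j+4}(F^-)=\sigma_{j-2}(F^-),
\]
and its terminal point lies in
\[
I_j(F^-)\cap I_{j+4}(F^-)=\sigma_j(F^-).
\]
Hence, in the cyclic sequence of open arcs
\[
\sigma_0(F^+),\ \sigma_0(F^-),\ \sigma_2(F^+),\ \sigma_2(F^-),\ \sigma_4(F^+),\ \sigma_4(F^-),
\]
each arc meets the next. By Lemma \ref{none}, the three arcs of $F^+$ lie in three different path components of $M^+$, and the three arcs of $F^-$ lie in three different path components of $M^-$.

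Form the bipartite graph whose vertices are the components of $M^+$ and of $M^-$, with an edge for each component of $M^+\cap M^-$. We have just found a cycle of length six in this graph. So the map
\[
H_0(M^+\cap M^-)\to H_0(M^+)\oplus H_0(M^-)
\]
has nontrivial kernel. By the Mayer--Vietoris sequence, this contradicts $H_1(\Db)=0$.
\end{proof}

\section{Realization of mapping class groups and their subgroups}\label{sec_cons}

\subsection{The compactly supported group and the whole group}
\begin{proof}[Proof of Theorem \ref{compact}]
Since $\xi(X)\ge2$, the surface $X$ contains a compact $\pi_1$-injective subsurface $\Sigma$ which is a five-holed sphere, if $X$ is planar, or a two-holed torus, if $X$ has positive genus. For $X$ of infinite type, this is seen by exhausting $X$ by compact $\pi_1$-injective subsurfaces. Let $H<\Mod_c(X)$ have finite index. Then $\Gamma=\iota^{-1}(H)$ has finite index in $\Mod(\Sigma)$. A realization of $H$, composed with $\iota$, would contradict Theorem \ref{local}.
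\end{proof}

The same proof applies if $\Mod_c(X)$ is defined using only compactly supported isotopies, since $\iota$ factors through that group.

\begin{proof}[Proof of Theorem \ref{whole}]
A finite index subgroup of $\Mod(X)$ meets $\Mod_c(X)$ in a finite index subgroup of $\Mod_c(X)$. So if $\xi(X)\ge2$, it has no realization by Theorem \ref{compact}. If $\xi(X)\le1$, then $X$ is a sphere with at most four punctures or a torus with at most one. In these cases $\Mod(X)$ has a free, possibly trivial, subgroup of finite index. Such a subgroup is realized by choosing any representatives of a free basis.
\end{proof}

\subsection{Other cases}
\begin{proof}[Proof of Corollary \ref{others}]
In each case we exhibit a five-holed sphere $\Sigma$ such that the preimage $\Gamma_0<\Mod(\Sigma)$ of the given group satisfies $\Gamma_0Z=\Mod(\Sigma)$. The preimage $\Gamma$ of a finite index subgroup then has the property that $\Gamma Z$ has finite index in $\Mod(\Sigma)$, and Theorem \ref{local} applies. Recall that $\Mod(\Sigma)$ is generated by Dehn twists.

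(1) Let $X$ be the open disc with the marked points removed, a sphere with $n+1\ge5$ punctures. Take any $\pi_1$-injective five-holed sphere $\Sigma\subset X$. The map $\iota$ factors through $B_n$, and a realization on the disc restricts to an action on $X$.

(2) Choose $\Sigma$ so that its complement consists of an annulus with core curve $\delta$, together with three surfaces of positive genus, each with one boundary component. This is possible for $g\ge4$. Every simple closed curve in $\Sigma$ is null-homologous or homologous to $\pm\delta$. So every twist in $\Sigma$ lies in the Torelli group, possibly after multiplication by the boundary twist $T_\delta^{-1}$.

(3) Choose $\Sigma$ so that its complement consists of five surfaces of positive genus. Every curve in $\Sigma$ is then separating, so $\iota(\Mod(\Sigma))$ lies in the Johnson kernel.

(4) Cutting the boundary of the handlebody along a complete system of $g$ meridians gives a sphere with $2g\ge6$ holes, in which every simple closed curve bounds a disc in the handlebody. Choose $\Sigma$ inside it. Twists about such curves extend over the handlebody.
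\end{proof}

Finally, the bound in (1) cannot be lowered. The pure braid group on three strands is the product of a free group of rank two and the center, which is generated by the boundary twist. It is realized by representing the boundary twist in a collar of the boundary, and a basis of the free group outside that collar.

\end{document}
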